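\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\sA}{\mathbf{A}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Rational points on a cubic surface with a cusp and two nodes}
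\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant, for the split cubic
surface of singularity type $\sA_2+2\sA_1$. Its universal torsor is given by
five equations in twelve variables. Where lattice point counting fails, we
view the points of the torsor as near coincidences between two sets of
fractions, and count these with the large sieve.
\end{abstract}

\maketitle

\section{Introduction}

Let $V\subset\PP^3$ be the cubic surface
$$
x_0x_1x_2=x_3^2(x_1+x_2+x_3),
$$
and let $U\subset V$ be the complement of its eight lines. For a rational
point with coprime integer coordinates put $H(x)=\max|x_i|$. The subject of
this paper is the behaviour of
$$
N(P):=\#\{x\in U(\Q): H(x)\le P\},
$$
as $P\to\infty$. The surface has a singularity of type $\sA_2$ at
$(1:0:0:0)$, and nodes at $(0:1:0:0)$ and $(0:0:1:0)$. Over $\overline\Q$ it
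is the only cubic surface with these singularities \cite{bw}. Manin's
conjecture \cite{fmt} predicts that $N(P)\sim cP(\log P)^6$, and Peyre
\cite{peyre} has proposed a value for $c$.

The conjecture is open for every smooth cubic surface over $\Q$. Among the
singular ones it tends to become harder as the number $n$ of $(-2)$-curves on
the minimal desingularisation falls. For $n=6$ there is the toric type
$3\sA_2$, covered by Batyrev and Tschinkel \cite{bt}, together with work of de
la Bret\`eche, Browning and Derenthal \cite{bbd} on $\mathbf{E}_6$ and of
Baier and Derenthal \cite{baier} on $\sA_5+\sA_1$. For $n=5$, Browning and
Derenthal \cite{bd} treat $\mathbf{D}_5$ and Le Boudec \cite{lb1} treats
$2\sA_2+\sA_1$. The first example with $n=4$, of type $\mathbf{D}_4$, is also
due to Le Boudec \cite{lb2}. He points to the remaining types with $n\le4$ as
a much harder problem, since their universal torsors are not hypersurfaces.
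One of them is Cayley's cubic, of type $4\sA_1$. Here Heath-Brown \cite{hb}
found the order of magnitude, and an asymptotic formula is obtained in a very
recent preprint of Zhao \cite{zhao}. Another is $V$, for which we have not
found even the order of magnitude of $N(P)$ in the literature.

\begin{thm}\label{main}
As $P\to\infty$ we have $N(P)\sim cP(\log P)^6$, where
$c=\omega_\infty\mathfrak{S}/2880$, with
$$
\mathfrak{S}:=\prod_p\Big(1-\frac1p\Big)^7\Big(1+\frac7p+\frac1{p^2}\Big)
$$
and
$$
\omega_\infty:=\iint_{\R^2}
\frac{\d y_1\d y_2}{\max\{|y_1+y_2+1|,|y_1^2y_2|,|y_1y_2^2|,|y_1y_2|\}}.
$$
Moreover, $c$ is the constant predicted by Peyre.
\end{thm}

Theorem \ref{main} will follow from two estimates for the number of torsor
points in a box. To describe them, let
$$
\z=(a_1,a_2,b_1,b_2,c_1,c_2,d_1,d_2,k,l,m_1,m_2),
$$
and consider the five equations
\begin{align}
b_im_i&=a_ib_jd_j+c_id_il,\label{e1}\\
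b_ik&=a_ic_jd_j^2+c_id_im_j,\label{e2}\\
m_1m_2&=a_1a_2d_1d_2+kl.\label{e3}
\end{align}
Whenever $i$ and $j$ are attached to these coordinates, it is understood that
$\{i,j\}=\{1,2\}$. We call two coordinates \emph{adjacent} if their product is
one of
$$
a_1a_2,\quad m_1m_2,\quad kl,\quad a_ib_j,\quad a_id_j,\quad c_id_i,\quad
c_il,\quad c_im_j,\quad b_ik,\quad b_im_i.
$$
Let $\YY$ be the scheme of solutions to \eqref{e1}--\eqref{e3} at which no two
non-adjacent coordinates both vanish. Thus $\YY(\Z)$ consists of the integer
solutions whose non-adjacent coordinates are coprime. It carries the form
$$
\omega:=\frac{\d l}{b_1b_2}\prod_{i=1,2}\d a_i\d b_i\d c_i\d d_i,
$$
and we use the same letter for the associated real and $p$-adic measures.

Each coordinate will be given a nominal size, written with the corresponding
capital letter. Let $\TT$ be the group of vectors
$\bt=(A_1,\ldots,M_2)\in\R_{>0}^{12}$ at which, in each of the five equations,
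the three monomials are equal. For $\bt\in\TT$ we set
$$
Y:=A_jB_iC_iD_i^2=C_1C_2D_1D_2L,\qquad X=X(\bt):=A_1A_2Y.
$$
The seven numbers $Y,B_i,C_i,D_i$ are coordinates on $\TT$, and
$\mathrm{d}\bt$ will denote the product of their multiplicative Haar measures.
Let $\TT_1$ be the set of $\bt\in\TT$ whose entries are all at least $1$. For a
function $W$ on $\YY(\R)$ we put
$$
S(\bt;W):=\sum_{\z}W(\bt^{-1}\z),
$$
where the sum is over $\z\in\YY(\Z)$ with no zero coordinate. Our first
estimate is an upper bound that holds for boxes of every shape.

\begin{thm}\label{upper}
There is a function $\EE\ge0$ on $\TT_1$ such that
$$
S(\bt;1_\KK)\ll_\KK X(1+\EE(\bt))
$$
for every compact $\KK\subset\YY(\R)$, and such that
$$
\int_{P<X(\bt)\le2P}\EE(\bt)\d\bt\ll(\log P)^{5.9}\qquad(P\ge2).
$$
\end{thm}

The second is an asymptotic formula for boxes with no short side.

\begin{thm}\label{box}
Let $\eta>0$, and let $W$ be a continuous function of compact support on
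$\YY(\R)$. Then
$$
S(\bt;W)=X\Big(\mathfrak{S}\int_{\YY(\R)}W\omega+o(1)\Big)
$$
as $X\to\infty$, uniformly for $\bt\in\TT$ with all entries at least $X^\eta$.
\end{thm}

There are several ways to fix coordinates so that four of the others run over
a lattice of rank $2$. For many boxes one of these lattices is dense enough to
be useful. Upper bounds then follow as in the work of Heath-Brown \cite{hb},
and asymptotic formulae follow with the help of the circle method. However, in
a positive proportion of the boxes all the lattices that we use are too
sparse.

For these boxes we exploit the $\sA_2$ singularity. We will see in
\S\ref{s:pairs} that a point of $\YY(\Z)$ gives a pair of fractions
$\xi_1,\xi_2$ with $\xi_1+\xi_2\ll1/J$, where $J=Y/(A_1A_2)$. Essentially
$\xi_i=\nu/n$, where $n=b_ic_id_i^2$ and $\nu^2(\nu+a_i)\equiv0\bmod n$. So
the two fractions depend on disjoint sets of variables, and there are about
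$A_i^2J$ choices for $\xi_i$. Once $A_1A_2$ is large, the scale $1/J$ is
coarse enough for the pairs to be counted by Cauchy's inequality and the large
sieve. When $A_1A_2$ is small the same argument gives an upper bound, but we
can afford to lose only a small power of $\log X$. This is arranged by means
of Hooley's $\Delta$-function \cite{hooley} and a device of Erd\H{o}s
\cite{erdos}.

The use of spacing properties to obtain a large sieve inequality for roots of
a congruence goes back to Fouvry and Iwaniec \cite{fi}. The general plan of
counting in boxes, and discarding the extreme ones by a sharp upper bound, is
also found in \cite{bbdg} and \cite{zhao}. We make no attempt to extract an
explicit error term in Theorem \ref{main}.

\begin{notat}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$.
The divisor functions are $\tau$ and $\tau_3$, and $\ell=\log(X+2)$. The
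letter $\ve$ stands for a small positive number, not necessarily the same at
each appearance. Implied constants may depend on $\ve$, $\eta$, $\KK$ and $W$.
\end{notat}

\section{Interpretation of the constant}\label{s:const}

Projection from the $\sA_2$ point is a birational map from $V$ to $\PP^2$,
with inverse
$$
\varphi(\y)=\big(y_3^2(y_1+y_2+y_3),\,y_1^2y_2,\,y_1y_2^2,\,y_1y_2y_3\big).
$$
It identifies $U$ with the set on which
$y_1y_2y_3(y_1+y_3)(y_2+y_3)(y_1+y_2+y_3)\ne0$. The minimal desingularisation
$\widetilde V$ is the blow-up of the six base points of $\varphi$. These are
$(0:1:-1)$, $(1:0:-1)$, $(0:1:0)$, $(1:0:0)$, and the points infinitely near
to the last two along $y_1=0$ and $y_2=0$, respectively.

Each centre is the transversal intersection of two curves, taken from the six
lines above and the earlier exceptional curves. On the universal torsor,
blowing up such a point amounts to extracting a new common factor from the two
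corresponding sections, and requiring that the quotients do not both vanish.
After six steps we reach
\begin{equation}\label{subst}
\begin{aligned}
y_i&=a_jb_ic_id_i^2, & y_3&=c_1c_2d_1d_2l,\\
y_j+y_3&=c_jd_jb_im_i, & y_1+y_2+y_3&=b_1b_2k.
\end{aligned}
\end{equation}
The twelve coordinates cut out the negative curves of $\widetilde V$, and
adjacent coordinates correspond to curves that meet. In this way $\YY$ is the
universal torsor of $\widetilde V$, with group $\mathbb{G}_m^7$, and $\TT$ is
the identity component of the real points of that group. The construction is
valid over $\Z$. (The Cox rings of all singular cubic surfaces are described
in \cite{cox}.) The map from $\YY$ to $V$ is
$$
\x(\z)=\frac{\varphi(\y)}{b_1b_2c_1c_2d_1^2d_2^2}
=(c_1c_2kl^2,\,a_1a_2y_1,\,a_1a_2y_2,\,a_1a_2y_3).
$$
We write $H(\z)$ for the sup norm of $\x(\z)$, so that
$H(\bt\z)=X(\bt)H(\z)$.

\begin{lem}\label{l:param}
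An integer solution of \eqref{e1}--\eqref{e3} lies in $\YY(\Z)$ if and only if
\begin{gather}
\text{$a_i$, $b_i$, $c_id_i$ are pairwise coprime for $i=1,2$},\label{c1}\\
\gcd(b_1c_1d_1,b_2c_2d_2)=\gcd(a_1,c_2)=\gcd(a_2,c_1)=1,\label{c2}\\
\gcd(l,d_1d_2)=1,\label{c3}\\
\gcd(a_1a_2,kl)=1.\label{c4}
\end{gather}
In this case $\x(\z)$ is primitive. The points of $\YY(\Z)$ with no zero
coordinate map onto $U(\Q)$, with fibres of size $2^7$.
\end{lem}

\begin{proof}
The four conditions concern non-adjacent pairs. Given them, \eqref{e1} shows
that $l$ is coprime to $b_im_i$, and that $m_i$ is coprime to
$a_ib_jc_id_1d_2$. Likewise \eqref{e2} shows that $k$ is coprime to
$c_id_im_j$, and that $m_j$ is coprime to $a_i$. This accounts for all the
other non-adjacent pairs. It follows that $\y$ and $\x(\z)$ are primitive, and
that
\begin{gather*}
|b_i|=\gcd(y_i,y_1+y_2+y_3),\\
|c_id_i|=\gcd(y_i,y_3),\qquad |c_i|d_i^2=\gcd(y_i,y_3^2).
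\end{gather*}
Conversely, a point of $U(\Q)$ determines a primitive $\y$ up to sign. These
formulae then define integers $b_i,c_i,d_i$ up to sign, and \eqref{subst}
defines the remaining coordinates. They are integers and satisfy
\eqref{c1}--\eqref{c4}.
\end{proof}

Since $b_i$ and $c_id_i$ never vanish together, $\YY$ is covered by four open
subsets of affine $9$-space. Their coordinates are the $a_i,b_i,c_i,d_i$ and
one of $l,m_1,m_2,k$. With the first eight held fixed we have
$$
\frac{\d l}{b_1b_2}=\frac{\d m_i}{c_id_ib_j}=\frac{\d k}{c_1c_2d_1d_2}.
$$
Hence $\YY$ is smooth over $\Z$ and $\omega$ is a gauge form on it. Therefore
\begin{equation}\label{padic}
\omega(\YY(\Z_p))=\frac{(p-1)^7\,\#\widetilde V(\F_p)}{p^9}
=\Big(1-\frac1p\Big)^7\Big(1+\frac7p+\frac1{p^2}\Big).
\end{equation}

The group $\TT$ acts freely and properly on $\YY(\R)$, with compact quotient.
We may therefore choose a continuous function $W_0\ge0$ of compact support
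with
\begin{equation}\label{unity}
\int_\TT W_0(\bt^{-1}\z)\d\bt=1\qquad(\z\in\YY(\R)).
\end{equation}
After translating by an element of $\TT$, we can assume that its support lies
in $[-1,1]^{12}$. Replacing $a_1,a_2,l$ by $\y$, we find that
$$
\frac{\omega}{H(\z)}=\frac{\d\y}{\max_\nu|\varphi_\nu(\y)|}
\prod_{i=1,2}\frac{\d b_i\d c_i\d d_i}{|b_ic_id_i|}.
$$
It follows that
\begin{equation}\label{real}
\int_{\YY(\R)}\frac{W_0\,\omega}{H}=2^7\omega_\infty.
\end{equation}

Finally, taking logarithms identifies $\TT_1$ with the nef cone of
$\widetilde V$. Hence
\begin{equation}\label{alpha}
\meas\{\bt\in\TT_1:X(\bt)\le P\}=\tfrac17\alpha(\log P)^7,
\end{equation}
where $\alpha$ is Peyre's cone constant. For a split smooth cubic surface this
constant is $1/120$, by \cite{der}. According to \cite[Theorem 1.3]{djt}, one
passes to a singular surface by dividing by the order of the Weyl group of its
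singularities. Here the order is $24$, and so $\alpha=1/2880$.

The surface $\widetilde V$ is split, so its Brauer group contributes nothing.
The numbers \eqref{padic} are its $p$-adic densities with their convergence
factors, and $\omega_\infty$ is its real density, computed in the chart
$x_3=1$. Thus $c=\alpha\omega_\infty\mathfrak{S}$ is Peyre's constant. This
way of reading the constant on the torsor is due to Salberger \cite{sal}.

\section{Proof of Theorem \ref{main}}\label{s:main}

In this section we assume Theorems \ref{upper} and \ref{box}. Let $w\ge0$ be
continuous, with compact support in $(0,\infty)$. By Lemma \ref{l:param} and
\eqref{unity} we have
$$
\sum_{x\in U(\Q)}w\Big(\frac{H(x)}P\Big)=2^{-7}\int_\TT S(\bt;W_\lambda)\d\bt,
$$
where $\lambda=X(\bt)/P$ and $W_\lambda(\z)=W_0(\z)w(\lambda H(\z))$. The
integrand vanishes unless $\bt\in\TT_1$ and $\lambda$ lies in a fixed compact
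subset of $(0,\infty)$. Theorem \ref{upper}, \eqref{alpha} and a dyadic
summation therefore give
\begin{equation}\label{order}
N(P)\ll P(\log P)^6\qquad(P\ge2).
\end{equation}
Note that this does not use Theorem \ref{box}.

The relevant $\bt$ with an entry less than $X^\eta$ form a set of measure
$O(\eta(\log P)^6)$. By Theorem \ref{upper} they contribute
$O(\eta P(\log P)^6+P(\log P)^{5.9})$, with constants independent of $\eta$.
To the other $\bt$ we apply Theorem \ref{box}. It holds uniformly for the
$W_\lambda$, since they have a common compact support and form a compact
family in the sup norm. Letting $P\to\infty$ and then $\eta\to0$, we deduce
from \eqref{real} and \eqref{alpha} that
\begin{align*}
\lim_{P\to\infty}\frac1{P(\log P)^6}\sum_{x\in U(\Q)}w\Big(\frac{H(x)}P\Big)
&=\frac{\alpha\mathfrak{S}}{2^7}\int_0^\infty\Big(\int_{\YY(\R)}W_\lambda\,\omega\Big)\d\lambda\\
&=c\int_0^\infty w(\lambda)\d\lambda.
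\end{align*}
We now approximate the characteristic function of $[\ve,1]$ from above and
below, and use \eqref{order} for the points of height less than $\ve P$.
Theorem \ref{main} follows.

\section{Trinomial equations}\label{s:tri}

Each of the equations \eqref{e1}--\eqref{e3} involves eight variables,
arranged in three monomials with no variable in common. In this section we
treat one such equation by itself. The argument is a simple form of the circle
method, of the kind developed much more generally in \cite{bbdg}.

Let $\Pi$ be either a product of at most four distinct variables, in which
case we call it \emph{multilinear}, or else $z_1z_2z_3^2$. Give the variables
sizes $Z_\nu\ge1$. Let $Z$ be the product of the sizes, and let $T$ be the
value of $\Pi$ at them. Define
$$
f(\theta):=\sum e(\theta\Pi(\z)),\qquad
R(\theta):=\min_{q\ge1}\big(q+T\|q\theta\|\big).
$$
Here each $z_\nu$ runs over the non-zero integers in an interval on which
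$z_\nu\ll Z_\nu$, and in a residue class to a fixed modulus $q_0$.

\begin{lem}\label{l:moment}
Let $s>2$ if $\Pi$ is multilinear, and let $s=25$ otherwise. Then there exists
$\delta>0$ such that
$$
\int_{\{\theta\in[0,1]:\,R(\theta)\ge Q\}}|f(\theta)|^s\d\theta
\ll_{s,q_0}Z^sT^{-1}Q^{-\delta}\qquad(Q\ge1).
$$
\end{lem}

\begin{proof}
We may assume that $T$ is large. We have $1\le R(\theta)\ll T^{1/2}$ and
$R(n\theta)\ge R(\theta)/n$. Moreover the set where $R\le Q$ has measure
$O(Q^2/T)$.

Suppose first that $\Pi=z_1z_2z_3z_4$, with $Z_4$ the largest size. Shorter
products are included by taking some sizes equal to $1$. Then
$f(\theta)\ll G(q_0\theta)$, where
$$
G(\theta):=\sum_{z_1,z_2,z_3}\min\{Z_4,\|\theta z_1z_2z_3\|^{-1}\}
$$
and the sum is over $0<|z_\nu|\ll Z_\nu$. We claim that
\begin{equation}\label{G}
G(\theta)\ll TR(\theta)^{-1+\ve}+T^{9/10+\ve}\ll TR(\theta)^{-1/6}.
\end{equation}

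If $R(\theta)>T^{1/10}$, Dirichlet's theorem gives a reduced fraction $r/q$
with $|\theta-r/q|\le q^{-2}$ and $T^{1/10}\ll q\ll T^{9/10}$. The divisor
bound and \cite[Lemma~2.2]{vaughan} then yield
$$
G(\theta)\ll T^{1+\ve}(q^{-1}+Z_4^{-1}+qT^{-1})\ll T^{9/10+\ve}.
$$
Otherwise $\theta=r/q+\beta$, with $r/q$ reduced and
$R(\theta)=q(1+T|\beta|)\le T^{1/10}$. Put $n=z_1z_2z_3$. If $q\nmid n$ then
$\|\theta n\|\ge1/(2q)$, and these terms contribute
$O(qT/Z_4)=O(T^{17/20})$. If $q\mid n$ then $\|\theta n\|=|\beta n|$, and the
summand is
$$
\ll Z_4\Big((1+T|\beta|)\frac{|n|}{Z_1Z_2Z_3}\Big)^{-1+\ve}.
$$
We sum this over $z_\nu$ divisible by $q_\nu$, for each factorisation
$q=q_1q_2q_3$. This gives \eqref{G}.

In the multilinear case $Z=T$. Where $R\le T^{1/10}$ we have
$f\ll TR^{-1+\ve}$, and a dyadic summation suffices. Elsewhere we combine
$f\ll T^{9/10+\ve}$ with $\int_0^1|f|^2\ll T^{1+\ve}$.

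Now let $\Pi=z_1z_2z_3^2$. We apply Cauchy's inequality to the sum over
$z_1,z_2$, and factorise the resulting difference of squares. This leads to a
sum with four linear variables, and \eqref{G} gives
$$
f(\theta)\ll Z\big(Z_3^{-1/2}+R(\theta)^{-1/12}\big).
$$
Alternatively we may fix $z_3$ and apply \eqref{G} to the sum over $z_1,z_2$.
This gives $f(\theta)\ll Z(R(\theta)/Z_3^2)^{-1/6}$. We use the first bound if
$Z_3>R(\theta)^{1/4}$, and the second otherwise. Hence
$f\ll ZR^{-1/12}$, and a dyadic summation finishes the proof.
\end{proof}

Now take one of the five equations, and let $\bt\in\TT_1$. Write $\bv$ for the
vector of its eight variables and $Z_1,\ldots,Z_8$ for their sizes. Let $T$ be
the common size of the three monomials, and put $\VV=Z_1\cdots Z_8/T$. We
consider solutions in non-zero integers $v_\nu\ll Z_\nu$. The Leray measure of
the equation will be denoted by $\omega'$.

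\begin{lem}\label{l:tri}
\textup{(i)} There are $O(\VV)$ solutions. For $0<\vartheta\le1$, at most
$O(\vartheta^{1/2}\VV)$ of them have $|v_\nu|\le\vartheta Z_\nu$ for some
$\nu$. For a prime $p$, at most $O(p^{-1/2}\VV)$ have a coordinate divisible
by $p$, and at most $O(p^{-26/25}\VV)$ have two such coordinates.

\textup{(ii)} Let $\Phi$ be continuous, with compact support in $(\R^*)^8$.
For each prime $p$ let $\psi_p$ be a function of $\bv\bmod p$, equal to $1$
for all but finitely many $p$. Then, as $\min Z_\nu\to\infty$,
$$
\frac1\VV\sum_{\bv}\Phi\Big(\frac{v_1}{Z_1},\ldots,\frac{v_8}{Z_8}\Big)
\prod_p\psi_p(\bv)\longrightarrow
\int\Phi\,\omega'\cdot\prod_p\int\psi_p\,\omega'.
$$
The integrals are over the solutions in $\R^8$ and $\Z_p^8$, and the product
converges absolutely.
\end{lem}

\begin{proof}
Number the monomials so that $\Pi_2$ and $\Pi_3$ are multilinear. For the
moment allow them to have different sizes $T_1,T_2,T_3$, and any non-zero
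integer coefficients. Such coefficients do not alter the norms of the three
exponential sums. By Lemma \ref{l:moment} and H\"older's inequality with
exponents $25,\frac{25}{12},\frac{25}{12}$, the number of solutions is
$$
\ll Z_1\cdots Z_8\,T_1^{-1/25}(T_2T_3)^{-12/25}.
$$
Part (i) follows on replacing the appropriate sizes by $\vartheta Z_\nu$ or
$Z_\nu/p$. For the last assertion, note that a prime dividing two of the
monomials divides the third. The worst case is then that of two variables in
$\Pi_2$, or two in $\Pi_3$.

For (ii) it is enough to treat a box and a single residue class. By the same
use of H\"older's inequality, the $\theta$ with $R(\theta)\ge Q$ contribute
$O(Q^{-\delta}\VV)$, for some $\delta>0$. For fixed $Q$, each normalised
exponential sum converges uniformly on the remaining arcs to the product of a
complete sum and an oscillatory integral. The pointwise bounds in the proof of
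Lemma \ref{l:moment} pass to these limits. The product of the three limits at
$r/q+\beta/T$ is therefore $O((q(1+|\beta|))^{-25/12+\ve})$. Hence the
singular series and the singular integral converge absolutely, and they equal
the stated local densities in the usual way. It remains to let $Q\to\infty$.
\end{proof}

\section{Plane lattices}\label{s:lat}

We will often use the following familiar fact. In a convex plane region that
is symmetric about the origin, a lattice $\Lambda$ has
\begin{equation}\label{prim}
O\Big(1+\frac{\text{area}}{\det\Lambda}\Big)
\end{equation}
primitive vectors.

Each row of the table below begins with four coordinates, which we call
\emph{free}. The others form the \emph{base}, except that $k$ is left out in
the last row, where it is determined by the rest. For a fixed base, the
equations confine the free coordinates to a plane in $\Q^4$. The second column
lists its Pl\"ucker coordinates $p_{12},p_{13},p_{14},p_{23},p_{24},p_{34}$,
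up to sign.
$$
\renewcommand{\arraystretch}{1.5}
\begin{array}{l|l|l}
\text{free}&\text{Pl\"ucker coordinates}&\varrho\\ \hline
a_1,c_1,m_1,k&
\underline{b_1},\ d_1l,\ d_1m_2,\ \underline{b_2d_2},\ c_2d_2^2,\ a_2d_1^2d_2&
\frac{A_1C_1}{B_1}\\
a_1,b_1,l,m_2&
\underline{c_1d_1},\ m_1,\ k,\ \underline{b_2d_2},\ c_2d_2^2,\ a_2d_1d_2&
\frac{A_1B_1}{C_1D_1}\\
b_1,b_2,c_1,c_2&
d_1d_2l,\ \underline{a_1d_2^2},\ d_1m_2,\ d_2m_1,\ a_2d_1^2,\ \underline{k}&
\frac{B_1B_2}{D_1D_2L}\\
b_1,c_1,d_2,m_2&
a_1b_2^2,\ b_2d_1l,\ c_2d_1l^2,\ \underline{b_2m_1},&
\frac{B_1D_2}{B_2D_1L}\\[-4pt]
&\qquad c_2lm_1+a_1a_2b_2d_1,\ \underline{a_2d_1^2l}&
\end{array}
$$
We also allow the rows obtained by interchanging the indices $1$ and $2$. In
the first three rows the base satisfies one of the five equations. In the last
row it satisfies none.

\begin{lem}\label{l:lat}
Let $\bt\in\TT_1$, and let $\varrho$ be an entry in the last column. Then each
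base contributes $O(1+\varrho)$ to $S(\bt;1_\KK)$, and
$$
S(\bt;1_\KK)\ll X(1+\varrho^{-1}).
$$
\end{lem}

\begin{proof}
In each row, no variable of one underlined entry is equal or adjacent to a
variable of the other. The two entries are therefore coprime, so the Pl\"ucker
vector is primitive. Let $\Lambda$ be the lattice of integer points in the
plane. Its projection to the free coordinates in positions $\mu,\nu$ then has
determinant $|p_{\mu\nu}|$.

Since $\KK$ is compact, at least one underlined entry is comparable with its
nominal size. We use the corresponding projection. The vectors to be counted
are primitive, because the first two free coordinates are not adjacent. Now
\eqref{prim} gives the bound $O(1+\varrho)$.

Finally, the number of bases is $O(X/\varrho)$. In the first three rows this
follows from Lemma \ref{l:tri}, since $\VV=X/\varrho$. In the last row
$X/\varrho$ is the product of the seven sizes.
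\end{proof}

\section{Pairs of fractions}\label{s:pairs}

We begin with a single index, which we drop from the notation. Let
$\bt\in\TT_1$, and put
$$
J:=\frac{Y}{A_1A_2}=\frac{BCD^2}{A},\qquad F:=\frac JD,\qquad
\rho:=\frac{AC}{B},\qquad\sigma:=\frac{AB}{CD}.
$$
Thus $J$ is the same for both indices, $\rho=C^2D/F$ and $\sigma=B^2/F$.

By a \emph{quadruple} we mean non-zero integers $a\ll A$, $b\ll B$, $c\ll C$,
$d\ll D$, with $a,b,cd$ pairwise coprime. Choose integers $u,r$ with
\begin{equation}\label{ur}
br-cdu=a,\qquad\text{so that}\qquad\frac r{cd}-\frac ub=\frac a{bcd}.
\end{equation}
The two fractions on the left are reduced, and are determined modulo $1$. For
a quadruple of \emph{type I} we require $|b|\gg B$, and set $x=u/b$. For one
of \emph{type II} we require $|c|\gg C$ and $|d|\gg D$, and set $x=r/(cd)$.

\begin{lem}\label{l:space}
Fix the type, the value of $d$, positive integers $g\mid q$, and $x_0\in\R$.
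Consider the quadruples for which $qx$ lies in $[x_0,x_0+q/F]$ modulo $1$. The
number of them with $\gcd(q,b)=g$ is
$$
O\big((1+q\sigma)(1+g\rho)\big),
$$
and the number with $\gcd(q,cd)=g$ is
$$
O\big((1+q\rho)(1+g\sigma)\big).
$$
For type I the first bound holds without any restriction on the size of $d$.
\end{lem}

\begin{proof}
Choose $n\in\Z$ so that $qx-n$ lies in the interval.

Suppose that $\gcd(q,b)=g$, and write $qu/b-n=v/s$ in lowest terms. Then
$s=|b|/g$. For either type, \eqref{ur} gives $v/s-x_0\ll qB/(F|b|)$. Hence
$s\ll B$ and $v-sx_0\ll qB/F$. By \eqref{prim} there are $O(1+q\sigma)$
choices for $(v,s)$.

Each choice determines $b$ up to sign, and then $u$ modulo $s$. Since
$a\equiv-cdu\bmod s$, the primitive vector $(a,c)$ lies in a lattice of
determinant $s$. It also lies in a symmetric convex region of area
$O(AC|b|/B)$. This is clear for type I. For type II, \eqref{ur} determines
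$a/(bcd)$ to within $O(1/F)$, so that $a=\lambda c+O(A|b|/B)$ for a fixed
$\lambda$. Thus \eqref{prim} leaves $O(1+g\rho)$ choices for $(a,c)$.

Suppose next that $\gcd(q,cd)=g$, and write $qr/(cd)-n=v/s$ in lowest terms.
Now $s=|cd|/g$ is a multiple of $d_0=|d|/\gcd(d,g)$. We have $s/d_0\ll C$, and
\eqref{ur} gives $v-sx_0\ll qCD/F$. So there are $O(1+q\rho)$ choices for the
primitive vector $(v,s/d_0)$.

Each choice determines $c$ up to sign, and then $r$ modulo $s$. The primitive
vector $(a,b)$ satisfies $a\equiv br\bmod s$, and lies in a symmetric convex
region of area $O(AB|cd|/(CD))$. This time the assertion is clear for type II,
and follows from \eqref{ur} for type I. There are therefore $O(1+g\sigma)$
choices for $(a,b)$.
\end{proof}

We will use the large sieve in the following form. If no interval of length
$1/N$ contains more than $\kappa$ of the points $x_\nu$ modulo $1$, then
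\begin{equation}\label{ls}
\sum_{0<|n|\le N'}\Big|\sum_\nu\alpha_\nu e(nx_\nu)\Big|^2
\ll(N+N')\,\kappa\sum_\nu|\alpha_\nu|^2.
\end{equation}
In order to insert a divisor function on the left, we need a majorant built
from small divisors. The construction follows Erd\H{o}s \cite{erdos}.

\begin{lem}\label{l:erdos}
There is a function $w\ge0$, supported on the integers $q\le X^{1/20}$, such
that $\tau(n)\ll\sum_{q\mid n}w(q)$ for $n\le X^2$. Moreover
$$
\sum_q\frac{w(q)f(q)}q\ll_f\ell^{\,\nu}
$$
for any multiplicative $f\ge0$ with $f(q)\le\tau(q)^{O(1)}$ and
$f(p)=\nu+O(p^{-1/2})$.
\end{lem}

\begin{proof}
Assume that $X$ is large. List the prime factors of $n$ in increasing order,
with multiplicity. Let $n_0$ be the longest initial product that does not
exceed $X^{1/20}$, and let $p$ be the next prime in the list. If $n_0=n$ or
$p>X^{1/40}$, then $\tau(n)\ll\tau(n_0)$.

Otherwise $n_0>X^{1/40}$. Define an integer $u$ by
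$X^{1/(u+1)}<p\le X^{1/u}$, and put $s=120u/\log X$. If $s>1/4$ then
$p<e^{480}$, and $\tau(n)\ll n_0^{1/4}$ by the divisor bound. If $s\le1/4$,
then $n_0^s\ge e^{3u}$ and
$$
\tau(n)\le4^{u+1}\tau(n_0)\ll e^{-u}\tau(n_0)n_0^s
=e^{-u}\sum_{q\mid n_0}g_u(q).
$$
Here $g_u\ge0$ is the convolution of $\mu$ with $q\mapsto\tau(q)q^s$,
restricted to integers with no prime factor above $X^{1/u}$.

For $q\le X^{1/20}$ we take $w(q)=1+\sum_ue^{-u}g_u(q)$, the sum being over
those $u$ with $s\le1/4$. We add a further term $q^{1/4}$ if all prime factors
of $q$ are below $e^{480}$. For $p\le X^{1/u}$ we have $g_u(p)=1+O(s\log p)$
and $g_u(p^m)\le(m+1)p^{m/4}$. Since $\sum_{p\le X^{1/u}}s(\log p)/p\ll1$, the
last assertion follows on bounding each sum by its Euler product.
\end{proof}

Let $\mathcal{S}$ be a set of quadruples of one type, all satisfying
$\delta D<|d|\le2\delta D$. We attach to each quadruple the $|d|$ points
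$\xi=(x+n)/d$ of $\R/\Z$, with $n\in\Z$. The sum of $e(h\xi)$ over all these
points is
$$
E(h):=\sum_{\substack{(a,b,c,d)\in\mathcal{S}\\ d\mid h}}|d|\,e(hx/d).
$$

\begin{lem}\label{l:var}
We have
$$
\sum_{0<|h|\ll\delta J}|E(h)|^2\ll\delta^3(ABCD^2)^2\DD,
$$
where
\begin{equation}\label{D1}
\DD=X^\ve A^{-2}(1+\rho)(1+\sigma).
\end{equation}
If $\gamma:=\max\{\rho,\sigma\}\le1$ and $\min\{\rho,\sigma\}\le X^{-1/20}$,
then we may instead take
\begin{equation}\label{D2}
\DD=A^{-2}\big(\ell^{1+\ve}+\gamma\ell^{15/2}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\Delta(n)$ be the largest number of divisors of $|n|$ in an interval of
the form $(y,ey]$. We need the inequality $\Delta(mn)\le\tau(m)\Delta(n)$ and
the bound $\sum_{n\le y}\Delta(n)\ll y(\log2y)^\ve$. Both are in \cite{ht},
and a much sharper form of the second is in \cite{kt}. Write $G_d(n)$ for the
sum of $e(nx)$ over the members of $\mathcal{S}$ with a given $d$. By Cauchy's
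inequality, the sum to be estimated is
\begin{equation}\label{cs}
\ll(\delta D)^2\sum_d\Delta(d)\sum_{0<|n|\ll F}\tau(|n|)|G_d(n)|^2.
\end{equation}
To obtain \eqref{D1}, we bound $\Delta(d)\tau(|n|)$ by $X^\ve$, and apply
\eqref{ls} and Lemma \ref{l:space} with $q=1$. Here one notes that
$D^3F\cdot ABC=(ABCD^2)^2A^{-2}$.

For \eqref{D2} we insert Lemma \ref{l:erdos} in \eqref{cs}, and consider the
multiples $n$ of a fixed $q\le X^{1/20}$. If $\sigma\le X^{-1/20}$ we put
$g=\gcd(q,b)$, and otherwise we put $g=\gcd(q,cd)$. Split $G_d$ into sums
$G_{d,g}$ accordingly. In both cases Lemma \ref{l:space} shows that, for fixed
$d$ and $g$, an interval of length $q/F$ contains $O(1+g\gamma)$ of the points
$qx$.

The number of quadruples with a given $g$, weighted by $\Delta(d)$, is
$$
\ll\delta ABCD\,\ell^\ve\tau_3(g)/g.
$$
In the second case this is seen by writing $g=g_1g_2$, with $g_1\mid c$ and
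$g_2\mid d$. Hence \eqref{ls} gives
$$
\sum_d\Delta(d)\sum_{\substack{0<|n|\ll F\\ q\mid n}}|G_{d,g}(n)|^2
\ll\frac Fq\,\delta ABCD\,\ell^\ve\tau_3(g)\Big(\frac1g+\gamma\Big).
$$
By Minkowski's inequality the same bound holds for $G_d$, with
$\tau_3(g)(1/g+\gamma)$ replaced by $f_1(q)+\gamma f_2(q)$, where
$$
f_1(q)=\Big(\sum_{g\mid q}\sqrt{\tau_3(g)/g}\Big)^2,\qquad
f_2(q)=\Big(\sum_{g\mid q}\sqrt{\tau_3(g)}\Big)^2.
$$
Since $f_1(p)=1+O(p^{-1/2})$ and $f_2(p)=4+2\sqrt3<15/2$, the summation over
$q$ yields \eqref{D2}.
\end{proof}

We now restore the indices. Let $\DD_1,\DD_2$ be any values that Lemma
\ref{l:var} permits.

\begin{lem}\label{l:pair}
We have
$$
S(\bt;1_\KK)\ll X\big(1+\sqrt{\DD_1\DD_2}\big).
$$
For $0<\vartheta\le1$, the points at which one of the $a_i,b_i,c_i,d_i$ has
modulus at most $\vartheta$ times its nominal size contribute
$O(X(\vartheta+\sqrt{\DD_1\DD_2}))$.
\end{lem}

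\begin{proof}
Let $\z$ be counted by $S(\bt;1_\KK)$. Since $b_i$ is adjacent to neither
$c_i$ nor $d_i$, and $\KK$ is compact, we can assign a type to each of the
quadruples $(a_i,b_i,c_i,d_i)$. We fix the two types, and dyadic ranges
$\delta_iD_i<|d_i|\le2\delta_iD_i$, where $\delta_i\ll1$.

By \eqref{c2} we may write
\begin{equation}\label{lu}
l=u_1b_2d_2+u_2b_1d_1.
\end{equation}
Then \eqref{e1} shows that $b_i\mid a_i+c_id_iu_i$, so there are integers
$r_i$ satisfying \eqref{ur}. Use these $u_i,r_i$ to define $x_i$, and let
$\xi_i=x_i/d_i$. According to the types, $\xi_1+\xi_2$ is equal to
\begin{equation}\label{four}
\frac l{b_1d_1b_2d_2},\qquad\frac{m_1}{c_1d_1^2b_2d_2},\qquad
\frac{m_2}{b_1d_1c_2d_2^2}\qquad\text{or}\qquad\frac k{c_1d_1^2c_2d_2^2}.
\end{equation}
In every case $\xi_1+\xi_2\ll1/J'$, where $J'=\delta_1\delta_2J$. Furthermore,
the two quadruples and the real number $\xi_1+\xi_2$ determine $\z$.

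We majorise the condition on $J'(\xi_1+\xi_2)$ by a non-negative Schwartz
function whose Fourier transform is supported in $[-1,1]$. Poisson summation
bounds the number of $\z$ by
$$
O\Big(\frac1{J'}\sum_{|h|\le J'}|E_1(h)E_2(h)|\Big).
$$
Now $\prod_iA_iB_iC_iD_i^2=Y^2=XJ$. By Cauchy's inequality and Lemma
\ref{l:var}, the terms with $h\ne0$ contribute
$O(X\sqrt{\delta_1\delta_2\DD_1\DD_2})$. This can be summed over the dyadic
ranges. The term $h=0$ is $O(D_1D_2J^{-1}\#\mathcal{S}_1\#\mathcal{S}_2)$. Its
sum over the ranges is $O(X)$, and is $O(\vartheta X)$ if one variable is
restricted as in the statement.
\end{proof}

\section{Proof of Theorem \ref{upper}}

If some $\varrho$ in \S\ref{s:lat} is at least $1$, then Lemma \ref{l:lat}
allows us to take $\EE(\bt)=0$. So suppose that they are all less than $1$. In
particular $\rho_i,\sigma_i<1$. If $A_1A_2\ge X^{1/100}$ we may again take
$\EE(\bt)=0$, by Lemma \ref{l:pair} and \eqref{D1}.

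It remains to consider $A_1A_2<X^{1/100}$. The product of the values of
$\varrho$ in the last two rows of the table is
$$
\Big(\frac{B_i}{D_iL}\Big)^2=\Big(\frac{C_jD_j}{A_jD_i^2}\Big)^2,
$$
whence $C_jD_j<A_jD_i^2$. Also $B_j<C_jD_j$, because $\sigma_j<1$. It follows
that
$$
\frac Y{A_i}=B_jC_jD_j^2\le(C_jD_j)^3<A_j^3D_i^6.
$$
Thus $D_i>X^{0.16}$, and so $\rho_i\sigma_i=A_i^2/D_i<X^{-0.14}$. Hence
\eqref{D2} is available for both indices. By Lemmas \ref{l:lat} and
\ref{l:pair} we may take $\EE(\bt)=\min\{\EE',\EE''\}$, where
$$
\EE'=\frac1{\max\{\gamma_1,\gamma_2\}},\qquad
\EE''=\frac1{A_1A_2}\prod_{i=1,2}
\big(\ell^{1+\ve}+\gamma_i\ell^{15/2}\big)^{1/2},
$$
and $\ve$ is small and fixed.

The logarithms of $X,A_1,A_2,\rho_1,\sigma_1,\rho_2,\sigma_2$ form a system of
linear coordinates on $\TT$, and each is $O(\ell)$ on $\TT_1$. Any negative
power of $A_1A_2$ has a bounded integral with respect to $\log A_1$ and
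$\log A_2$. Let us say that the index $i$ is \emph{critical} if
$\gamma_i>\ell^{-13/2}$. This confines one of $\log\rho_i$, $\log\sigma_i$ to
an interval of length $O(\log\ell)$. We integrate over $P<X\le2P$ in three
parts.

If neither index is critical, then $\EE\ll\ell^{1+\ve}(A_1A_2)^{-1}$. The
contribution is $O(\ell^{5+\ve})$.

If exactly one index is critical, then
$$
\EE\le\EE'^{\,1/3}\EE''^{\,2/3}\ll\ell^{17/6+\ve}(A_1A_2)^{-2/3}.
$$
The contribution is $O(\ell^{35/6+\ve})$.

If both are critical, then
$$
\EE\le\EE'^{\,1/2}\EE''^{\,1/2}\ll\ell^{15/4+\ve}(A_1A_2)^{-1/2}.
$$
The contribution is $O(\ell^{23/4+\ve})$.

All three exponents are less than $5.9$, which proves Theorem \ref{upper}. In
particular we may use \eqref{order} from now on.

\section{Proof of Theorem \ref{box}}

We may assume that $W\ge0$. Throughout this section all entries of $\bt$ are
at least $X^\eta$. The argument depends on whether or not we have
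\begin{equation}\label{middle}
C_i\le B_iX^{\eta/2}\quad\text{and}\quad B_i\le C_iD_iX^{\eta/2}
\qquad(i=1,2).
\end{equation}

\subsection{The case in which \eqref{middle} fails}

By symmetry we can suppose that it fails for $i=1$. We use the first row of
the table if $C_1>B_1X^{\eta/2}$, and the second row otherwise. In either case
$\varrho\ge1$. The base $\bv$ satisfies a trinomial equation with
$\VV=X/\varrho$, and each base contributes $O(\varrho)$, by Lemma \ref{l:lat}.

By Lemma \ref{l:tri}(i), the bases with some $|v_\nu|\le\vartheta Z_\nu$
contribute $O(\vartheta^{1/2}X)$. Since $\vartheta$ is arbitrary, it suffices
to treat functions $W$ on whose support no base coordinate vanishes. Fix a
large number $y$. At a cost of $O(y^{-1/25}X)$, we may also discard the bases
in which a prime $p>y$ divides two coordinates.

Consider one of the remaining bases. We can assume that its non-adjacent
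coordinates are coprime, since otherwise it contributes nothing. Let $\Lambda$
be its lattice. The projection of $\Lambda$ to the first two free coordinates
is given by
$$
a_1b_2d_2+c_1d_1l\equiv0\pmod{b_1},\quad\text{or}\quad
b_1m_1\equiv a_1b_2d_2\pmod{c_1d_1}.
$$
It contains $(0,p_{12})$, and a vector $(1,n)$ with $|n|\le|p_{12}|$. When the
coordinates are divided by their nominal sizes, both vectors have length
$O(X^{-\eta/2})$. Take a reduced basis of the rescaled lattice. With respect
to it, the points to be counted lie in a box of area $O(\varrho)$ whose sides
are $\gg X^{\eta/2}$.

Let $\psi_p(\bv)$ be the proportion of classes in $\Lambda/p\Lambda$ that give
a point of $\YY(\F_p)$. We put $\psi_p(\bv)=0$ if $p$ divides two non-adjacent
base coordinates. This function depends only on $\bv\bmod p$. Suppose that we
impose the coprimality conditions only at the primes $p\le y$. The sum of $W$
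over $\Lambda$ is then a finite combination of Riemann sums, and equals
$$
\varrho\Big(\Phi\Big(\frac{v_1}{Z_1},\ldots,\frac{v_8}{Z_8}\Big)
\prod_{p\le y}\psi_p(\bv)+o(1)\Big),
$$
uniformly in $\bv$. Here $\Phi$ is the integral of $W$ with respect to the
first two free coordinates, divided by $|p_{12}|$. The points with a zero
coordinate are absorbed by the error term.

Next suppose that a coprimality condition fails at a prime $p>y$. If $p$
divides no base coordinate, then it divides no Pl\"ucker coordinate, and the
point must lie in $p\Lambda$. If $p$ divides one base coordinate, then it must
also divide a free coordinate. The table shows that each free coordinate is a
non-zero linear form on $\Lambda/p\Lambda$. So the number of points concerned
is
$$
\ll\varrho\Big(\frac1y+X^{-\eta/3}
+\sum_{\substack{p>y\\ p\mid v_1\cdots v_8}}\frac1p\Big).
$$
By Lemma \ref{l:tri}(i), the sum of this over all bases is
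$O(X(y^{-1/2}+X^{-\eta/3}))$.

We now restore the discarded bases in the main term, and apply Lemma
\ref{l:tri}(ii). The measure $\omega$ is the product of $\omega'$ with
$\mathrm{d}a_1\,\mathrm{d}c_1/|b_1|$ in the first row, and with
$\mathrm{d}a_1\,\mathrm{d}b_1/|c_1d_1|$ in the second. At a prime $p$ the
latter factor gives volume $1$ to $\Lambda\otimes\Z_p$. Hence
$$
\int\Phi\,\omega'=\int W\omega,\qquad\int\psi_p\,\omega'=\omega(\YY(\Z_p)).
$$
In view of \eqref{padic}, the theorem follows in this case on letting
$X\to\infty$ and then $y\to\infty$.

\subsection{The case in which \eqref{middle} holds}

Here \eqref{D1} becomes
\begin{equation}\label{Dsmall}
\DD_i=X^\ve\Big(\frac1{A_i^2}+\frac{C_i}{A_iB_i}+\frac{B_i}{A_iC_iD_i}
+\frac1{D_i}\Big)\ll X^{-\eta/2+\ve}.
\end{equation}
Let $\bv$ now denote the vector of the $a_i,b_i,c_i,d_i$. By Lemma
\ref{l:pair} we may assume that none of these coordinates vanishes on the
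support of $W$. Approximating from above and below, we may also assume that
$W$ is smooth. Then
$$
W(\bt^{-1}\z)=\Psi\Big(\tilde\bv,\frac{Jl}{b_1d_1b_2d_2}\Big),
$$
where $\tilde\bv$ is $\bv$ divided by its nominal sizes, and $\Psi$ is a
smooth function of compact support on $(\R^*)^8\times\R$.

If $\bv$ satisfies \eqref{c1} and \eqref{c2}, the integer solutions of
\eqref{e1}--\eqref{e3} above $\bv$ correspond to the $l$ in one class modulo
$b_1b_2$. If \eqref{c3} also holds, then $klm_1m_2\ne0$, since $|d_i|>1$. We
remove \eqref{c4} by M\"obius inversion, obtaining
$$
S(\bt;W)=\sum_q\mu(q)S_q.
$$
Here $S_q$ is the weighted number of solutions that satisfy
\eqref{c1}--\eqref{c3}, with $q\mid a_1a_2$ and $q\mid kl$.

Put $Q=X^{\eta/100}$, and consider a solution that is counted by $S_q$ for
some $q>Q$. Let $g=\gcd(y_1,y_2,y_3)$, in the notation of \eqref{subst}. Then
$g$ divides $a_1$, $a_2$ and $l$, so that $\x(\z)$ is divisible by both $q$
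and $g^2$. It therefore defines a point of $U(\Q)$ of height
$O(X/\max\{Q,g^2\})$. This point and $g$ determine $\y$ up to sign, and so
leave $O(X^\ve)$ possibilities for $\z$ and $q$. By \eqref{order} we have
$$
\sum_{q>Q}S_q\ll X^{1+\ve}\sum_{g\ge1}\frac1{\max\{Q,g^2\}}
\ll X^{1+\ve}Q^{-1/2}.
$$

For $q\le Q$ we introduce $u_i,r_i$ through \eqref{lu} and \eqref{ur}.
Condition \eqref{c3} becomes $\gcd(u_i,d_i)=1$, and \eqref{four} gives
$k=r_1c_2d_2^2+r_2c_1d_1^2$. The pair $(u_1,u_2)$ is unique modulo
$(b_1d_1,-b_2d_2)$. We sum over it modulo $q$ times this vector, and divide by
$q$. Poisson summation gives
\begin{equation}\label{poisson}
S_q=\frac1{q^2J}\sum_{h\in\Z}\sum_{\bv}
\widehat\Psi\Big(\tilde\bv,\frac h{qJ}\Big)
\sum_{u_1,u_2}e\Big(\frac{hu_1}{qb_1d_1}+\frac{hu_2}{qb_2d_2}\Big).
\end{equation}
The Fourier transform is taken in the last variable, and $u_i$ runs modulo
$qb_id_i$, subject to the conditions above.

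We first deal with $h\ne0$. Fix the residues of the $b_i,c_i,d_i,u_i,r_i$
modulo $q$, in one of $q^{10}$ ways. This decides whether $q$ divides
$a_1a_2$ and $kl$, and confines $u_i$ to at most one class modulo $qb_i$.
Remove the three conditions in \eqref{c2} by M\"obius inversion. Separate the
variables in $\widehat\Psi$ by Fourier inversion in $\tilde\bv$. The resulting
kernel is integrable and decays rapidly in $h/(qJ)$.

The two indices are now independent, and we drop them. For the primes dividing
$q$, the condition $\gcd(u,d)=1$ has already been decided. For the others we
sum $\mu(f)$ over the common divisors $f$ of $u$ and $d$ that are coprime to
$q$. On writing $d=fd'$ and $u=fu'$, and summing over $u'$, we find that each
index contributes a factor $\sum_f\mu(f)E_f(h)$, where
$$
E_f(h)=\sum_{d'\mid h}|d'|\sum_{a,b,c}\beta(a,b,c,fd')\,
e\Big(\frac h{d'}\cdot\frac{u'}{qb}\Big).
$$
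The coefficients satisfy $|\beta|\le1$, are independent of $h$ and $f$, and
are supported on quadruples of type I. The class of $u'$ modulo $qb$ is
determined by the other variables, and $cdfu'\equiv-a\bmod b$.

Thus $u'/b$ is the fraction $x$ belonging to $(a,b,c,df)$. By Lemma
\ref{l:space}, for fixed $d$ and $f$, an interval of length $1/(qF)$ contains
$O((1+\rho)(1+\sigma))$ of the points $u'/(qb)$. If $|h|\le RqJ$, with
$R\ge1$, then $h/d'\ll RqfF$. Cauchy's inequality and \eqref{ls} therefore
give
$$
\sum_{0<|h|\le RqJ}|E_f(h)|^2
\ll(RX)^\ve\,\frac{RqD^2F}f\,(1+\rho)(1+\sigma)
\sum_{\substack{a,b,c,d\\ f\mid d}}|\beta|^2.
$$
We sum over $f$ by means of
$|\sum_f\mu(f)E_f|^2\ll\ell\sum_ff|E_f|^2$. We then apply Cauchy's inequality
to the sum over $h$ and the three M\"obius variables that came from
\eqref{c2}. Each quadruple occurs for only $O(X^\ve)$ values of these
variables and of $f$. Taking $R$ to run over powers of $2$, and using
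\eqref{Dsmall}, we conclude that the terms with $h\ne0$ contribute
$$
\ll q^9X^{1+\ve}\sqrt{\DD_1\DD_2}\ll q^9X^{1-\eta/2+\ve}
$$
to \eqref{poisson}. The sum of this over $q\le Q$ is $o(X)$.

The term $h=0$ in \eqref{poisson} is
$$
\sum_{\substack{\bv\\ q\mid a_1a_2}}\pi_q(\bv)
\int_\R W(\bt^{-1}\z)\frac{\d l}{|b_1b_2|},
$$
where $\pi_q(\bv)$ is the proportion of $l$ in the given class modulo
$b_1b_2$ for which \eqref{c3} holds and $q\mid kl$. As $l$ increases by
$b_1b_2$, the value of $k$ increases by $c_1c_2d_1d_2$. A prime that divides
$b_1b_2$ cannot divide $l$, by \eqref{e1}. A prime that divides $c_1c_2d_1d_2$
cannot divide $k$, by \eqref{e2}. Hence $\pi_q(\bv)\le\tau(q)/q$ for
square-free $q$, and the sum over $q\le Q$ may be completed with an error
$O(X^{1+\ve}/Q)$. We have now shown that
$$
S(\bt;W)=\sum_{\bv}\prod_p\psi_p(\bv)
\int_\R W(\bt^{-1}\z)\frac{\d l}{|b_1b_2|}+o(X).
$$
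This time $\psi_p(\bv)$ is the proportion of $p$-adic integer solutions above
$\bv$ that lie in $\YY(\Z_p)$. It is taken to be $0$ if \eqref{c1} or
\eqref{c2} fails at $p$.

The function $\psi_p$ depends only on $\bv\bmod p$, takes values in $[0,1]$,
and has mean $\omega(\YY(\Z_p))$. It equals $1$ if $p$ divides no coordinate
of $\bv$, and is $1+O(1/p)$ if $p$ divides exactly one. Omitting the primes
$p>y$ therefore changes the sum by $O(X/y)$. What remains is a finite
combination of Riemann sums, and equals
$$
X\Big(\prod_{p\le y}\omega(\YY(\Z_p))\int_{\YY(\R)}W\omega+o(1)\Big).
$$
We let $y\to\infty$ and appeal to \eqref{padic}. This completes the proof of
Theorem \ref{box}, and with it that of Theorem \ref{main}.

\end{document}
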